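\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{ntt}{Notation}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{ex}[Thm]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\HH{\mathbb{H}}
\def\O{\mathcal{O}}
\def\An{\mathcal{A}}
\def\sm{\mathrm{sm}}
\def\id{\mathrm{id}}
\def\ii{\sqrt{-1}}

\begin{document}

\title[Torus action and metric expansion]{Canonical torus action and convergent metric expansion on symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Namikawa and Odaka identified each singularity of a smoothable projective symplectic variety with the vertex of a hyperK\"ahler cone. We show that, for a suitable identification, the singular Ricci-flat metric is a convergent series whose first term is the cone metric. The convergence is uniform up to the singular locus, which need not be isolated. The identification is unique up to isometries of the cone, so it singles out one $\C^*$-action on the germ. The two metrics differ by $O(r^{d-2})$, where $d\ge 4$ is read off from the coordinate ring of the cone. For isolated symplectic singularities no smoothability is needed. We also classify all germs of hyperK\"ahler metrics asymptotic to these cones, and show that the exponent $d-2$ is optimal among them for every cone.
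\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main result}
All varieties are defined over $\C$. Let $x\in X$ be a symplectic singularity in the sense of Beauville \cite{Be}. Kaledin \cite{Ka} conjectured that its germ is conical. Namikawa and Odaka \cite[Theorem 1.1]{NO} proved this when $X$ is a smoothable projective symplectic variety. Their conical model is the metric tangent cone $(C,g_C)$ of the singular Ricci-flat metric $g$ of $X$, and $g_C$ is hyperK\"ahler. Xu and Zhuang \cite{XZ} then proved Kaledin's conjecture in general. Odaka \cite{Od} showed that every symplectic singularity is the vertex of a hyperK\"ahler cone.

These theorems assert that an isomorphism $(C,0)\simeq (X,x)$ exists, and they leave two questions. First, the isomorphism is far from unique, so the torus action on $(X,x)$ is canonical only up to conjugation by an infinite-dimensional group. Is there a distinguished action? Second, how close is $g$ to $g_C$? In the smoothable case, \cite[Theorem 1.5]{NO} gives $|g-g_C|=O(r^\delta)$ at isolated singularities, for some unspecified $\delta>0$. At non-isolated ones, \cite[\S 6.2]{NO} gives a corresponding bound for K\"ahler potentials. These estimates rest on the work of Hein--Sun \cite{HS}, Chiu--Sz\'ekelyhidi \cite{CS} and Zhang \cite{Zh}.

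We answer both questions. Write $r$ for the distance to the vertex of $C$, and $\delta_a$ for the action of $a\in\C^*$, normalized by $\delta_a^*r=|a|r$. Let $\O(C)=\bigoplus_{k\ge0}R_k$ be the corresponding grading, and put
\[
d=d(C):=\min\{k\ge 4\mid R_k\neq 0\}.
\]
We denote by $\omega,\omega_C$ the K\"ahler forms, and by $\sigma,\sigma_C$ the holomorphic symplectic forms, of the two hyperK\"ahler structures.

\begin{Thm}\label{main}
Let $x\in X$ be a symplectic singularity with a metric $g$ on $X^{\sm}$, of one of the following two kinds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(X,L)$ is a polarized projective symplectic variety which has a projective symplectic resolution or a polarized smoothing, $g$ is the singular Ricci-flat metric in $2\pi c_1(L)$, and $x$ is any point.
\item The singularity is isolated, and $g$ is any hyperK\"ahler metric near $x$ with a bounded local K\"ahler potential.
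\end{enumerate}
Let $C$ be the tangent cone at $x$. Then there is a biholomorphism $\Phi\colon (C,0)\to (X,x)$ with $\Phi^*\sigma=\sigma_C$ and
\begin{equation}\label{expansion}
\Phi^*\omega=\omega_C+\sum_{\substack{p,q\ge 1\\ p+q\ge d-2}}\omega_{p,q},
\qquad
\delta_a^*\omega_{p,q}=|a|^2a^p\bar a^q\,\omega_{p,q},
\end{equation}
where, for some constant $A$,
\begin{equation}\label{bound}
|\omega_{p,q}|_{g_C}\le (Ar)^{p+q}\quad\text{on the whole of }C^{\sm}.
\end{equation}
In particular $|\Phi^*g-g_C|_{g_C}=O(r^{d-2})$, uniformly up to the singular locus.

Any two biholomorphisms satisfying \eqref{expansion} and \eqref{bound} differ by a $\C^*$-equivariant isometry of $C$. Hence the local $\C^*$-action $\Phi\delta_a\Phi^{-1}$ on $(X,x)$ depends only on $g$.
\end{Thm}

Case (i) is the hypothesis of \cite[Theorem 1.1]{NO}. At a smooth point, \eqref{expansion} is the normalization that defines Bochner's coordinates \cite{Bo}. So the theorem says that these coordinates, and the real analyticity of the metric in them, persist at symplectic singularities.

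\subsection{Outline of the proof}
We start from the polynomial convergence of \cite{CS,Zh}, which we use only along rays in $C^{\sm}$. Over such rays we attach a smooth divisor to the twistor space of $g$, lying over the point $x$. We then consider the sections of the twistor fibration which meet this divisor at $\zeta=\infty$. Such a section has a tangent direction at $\infty$, which is a point of $C$, and a value at $0$, which is a point of $X$. This correspondence is $\Phi$.

The same sections trivialize the twistor space over $\zeta\neq\infty$. Comparing the trivialization with its complex conjugate gives a family $G_\zeta$ of symplectic maps. A Hartogs type argument extends them to automorphisms of the whole germ $(C,0)$.

To recover the metric from $G$ we must deform twistor lines, with estimates that do not degenerate near the singular locus. We do this by induction on the codimension of the smallest symplectic leaf of $C$. The induction applies the construction above to $g_C$ itself, at the singular points of $C$.

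Several ingredients are classical. We use the twistor correspondence of \cite{HKLR} and Kodaira's theorem \cite{Kod}. On smooth manifolds, coordinates obtained from the sections through a point go back to \cite{NPT}, and deformations by symplectic regluing are studied in \cite{APSV}. Attaching a divisor to a polynomially convergent complex structure is an idea used in \cite{HHN}. Twistor methods for metrics asymptotic to a cone \emph{at infinity} appear in \cite{Kr,BF,Kot}.

\subsection{Variant results}
The family $G$ is a complete invariant, and it can be prescribed freely. It is a \emph{normal gluing datum} in the sense of Definition \ref{def:normal}. For example, the time-one flow of any convergent Hamiltonian
\[
\sum_{p,q\ge1}\zeta^{-q}H_{p,q},\qquad H_{p,q}\in R_{p+q+2},
\]
which satisfies a linear reality condition is such a datum. Let $K_C$ be the group of graded automorphisms of $C$ preserving $g_C$ and $\sigma_C$.

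\begin{Thm}\label{main2}
Let $C$ be any cone occurring in Theorem \ref{main}.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The isomorphism classes of hyperK\"ahler germs $(X,x,g,\sigma)$ asymptotic to $C$ \textup{(}Definition \ref{def:asym}\textup{)} are in bijection with the $K_C$-conjugacy classes of normal gluing data. Each of these germs has a bounded K\"ahler potential and satisfies the conclusions of Theorem \ref{main}.
\item For one of these germs, no biholomorphism $\varphi\colon (C,0)\to(X,x)$ satisfies $|\varphi^*g-g_C|_{g_C}=o(r^{d-2})$.
\end{enumerate}
\end{Thm}

\begin{Rem}
We prove both theorems for every metric asymptotic to an \emph{admissible} cone (Definition \ref{def:asym}). The hypotheses (i) and (ii) are used only to check this property, in Proposition \ref{prop:input}. We do not establish it for non-isolated singularities of non-smoothable varieties (cf.\ \cite[Conjecture 1.3]{NO}). Also, the optimality in (2) concerns germs. We do not claim that every compact $X$ attains the exponent.
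\end{Rem}

\subsection{Organization of this paper}
Section \ref{sec:prep} collects the results we quote and sets up the twistor language. Section \ref{sec:vertex} constructs $\Phi$ and $G$. Section \ref{sec:lines} reconstructs the metric from $G$, with uniform estimates. Section \ref{sec:proof} completes the proofs.

\section{Review and preparation on hyperK\"ahler cones}\label{sec:prep}

\begin{ntt}
The complex dimension is $2n$. In a hyperK\"ahler structure $(g,I,J,K)$ on $X^{\sm}$, the given complex structure is $I$. We put $\omega=\omega_I$, $\sigma=\omega_J+\ii\omega_K$ and
\[
\sigma(\zeta)=\sigma-2\ii\,\zeta\omega+\zeta^2\bar\sigma,\qquad \zeta^*=-1/\bar\zeta .
\]
Thus $\sigma(\zeta^*)=\bar\zeta^{-2}\,\overline{\sigma(\zeta)}$. The twistor space $Z(g)$ is $X^{\sm}\times\PP^1$ with its usual complex structure. The form $\sigma(\zeta)$ is holomorphic symplectic on the fiber over $\zeta$, the curves $\{y\}\times\PP^1$ are holomorphic, and $(y,\zeta)\mapsto(y,\zeta^*)$ is antiholomorphic.
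\end{ntt}

\subsection{Cones and conical charts}

\begin{defn}\label{def:cone}
In this paper a \emph{hyperK\"ahler cone} is an affine symplectic variety $(C,\sigma_C)$ with a good $\C^*$-action and a compatible hyperK\"ahler cone metric $g_C$ on $C^{\sm}$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The Euler field $E=r\partial_r$ and the fields $IE,JE,KE$ generate an action of $\HH^*$ on $C^{\sm}$ which extends that of $\C^*$. This action and the function $r$ extend continuously to $C$, and $r$ is proper and vanishes only at $0$.
\item $C=V\times C'$, compatibly with all structures, where $V$ is a flat quaternionic vector space and $C'$ has no non-zero functions of degree $1$.
\item Every automorphism of the analytic germ $(C,0)$ preserves the filtration by weighted order of vanishing.
\end{enumerate}
\end{defn}

We write $az=\delta_a(z)$ and $B_\varrho=\{r<\varrho\}$. We fix homogeneous generators $x_1,\dots,x_N$ of $\O(C)$, of degrees $d_i$, consisting of linear coordinates on $V$ and functions on $C'$. The element $j\in\HH^*$ acts antiholomorphically, with $j(az)=\bar a\,jz$, $j^2=\delta_{-1}$ and $j^*\sigma_C=\bar\sigma_C$. A \emph{sector} is the $\HH^*$-saturation of a compact subset of $C^{\sm}\setminus\{0\}$.

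The Poisson bracket has degree $-2$, so it vanishes at the vertex of $C'$. It vanishes nowhere else on $C'$, since there are only finitely many symplectic leaves \cite{Ka}. Hence
\begin{equation}\label{rank}
\text{the Poisson rank is $\dim V$ on $V=V\times\{0\}$, and is larger on $C\setminus V$.}
\end{equation}

\begin{defn}\label{def:asym}
Let $(X,x)$ be a normal analytic germ with a hyperK\"ahler structure on $X^{\sm}$. It is \emph{asymptotic to} $C$ if there are a biholomorphism $\varphi\colon(C,0)\to(X,x)$ and $\alpha>0$ such that
\begin{equation}\label{asym}
t^{-2}\delta_t^*\varphi^*(g,\sigma)=(g_C,\sigma_C)+O(t^\alpha)\qquad(t\to0)
\end{equation}
in every $C^k$-norm on compact subsets of $C^{\sm}\setminus\{0\}$. If both singularities are isolated, we also allow $\varphi$ to be a homeomorphism which is a diffeomorphism away from the base points.

A class of hyperK\"ahler cones is \emph{closed} if each member is asymptotic, at each of its points, to a member. A cone is \emph{admissible} if it belongs to a closed class.
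\end{defn}

\subsection{The metrics of Theorem \ref{main}}
We quote two convergence theorems.

\begin{Thm}\label{thm:quoted}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup{(\cite[Theorem 1.1]{CS})} Let $(Y,y,\omega)$ be a non-collapsed limit of complete polarized K\"ahler--Einstein manifolds with bounded Einstein constants. Suppose its germ at $y$ is biholomorphic to that of the tangent cone $C$. Then there are a biholomorphism $\varphi\colon(C,0)\to(Y,y)$ and $A,\alpha>0$ such that, for all small $t$, we have $\varphi^*\omega=\omega_C+\ii\partial\bar\partial v_t$ on $B_t\cap C^{\sm}$ with $|v_t|\le At^{2+\alpha}$.
\item \textup{(\cite[Theorem 1.4]{Zh})} Let $x\in X$ be an isolated algebraic log terminal singularity. Suppose that the two cones in its two-step stable degeneration coincide and have smooth link. Then a Ricci-flat K\"ahler metric near $x$ with bounded potential converges to the cone metric at a polynomial rate, with all derivatives, under a diffeomorphism of punctured neighborhoods.
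\end{enumerate}
\end{Thm}

\begin{Prop}\label{prop:input}
In both cases of Theorem \ref{main}, $g$ is asymptotic at $x$ to an admissible cone.
\end{Prop}

\begin{proof}
\emph{Case} (i). By \cite[\S1.1, Theorem 6.1]{NO}, $X$ is a non-collapsed polarized limit of compact hyperK\"ahler manifolds. So are its iterated tangent cones. We show that these cones form a closed class.

Let $Y$ be $X$ or one of these cones. Assume inductively that $Y^{\sm}$ is hyperK\"ahler and that every germ of $Y$ is a germ of $X$. Let $C$ be the tangent cone at $y\in Y$. By \cite{DS} it is a normal affine log terminal variety, homeomorphic to the metric completion of $C^{\sm}$, and $C^{\sm}$ is the set of points of volume density one. The variety $C$ depends only on the germ $(Y,y)$ \cite{LWX}, so $(C,0)\simeq(Y,y)$ by \cite[Theorem 1.1]{NO}. Using dilations, we see that every germ of $C$ is again a germ of $X$.

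Take $\varphi$ from Theorem \ref{thm:quoted}(1). The ratio of the volume forms of $\varphi^*\omega$ and $\omega_C$ is $|h|^2$ for a holomorphic unit $h$. Continuity of the Monge--Amp\`ere operator under uniform convergence gives $|h(0)|=1$. Now rescale and decrease $\alpha$. On a compact subset of $C^{\sm}$, the relative potential is $O(t^\alpha)$ in $C^0$ and the ratio of volume forms is $1+O(t^\alpha)$ in $C^k$. Savin's small perturbation theorem \cite{Sa} and Schauder estimates give \eqref{asym} for $g$, as in \cite{CS}.

Since $|\sigma|_g$ is constant, the forms $t^{-2}\delta_t^*\varphi^*\sigma$ are locally bounded on $C^{\sm}$. So the expansion of $\varphi^*\sigma$ into homogeneous forms starts in degree $2$. Call this term $\sigma_C$. Then \eqref{asym} holds, and the limit $(g_C,\sigma_C)$ is hyperK\"ahler.

For (a), let $\xi$ be a linear combination of $IE,JE,KE$. It is a bounded Killing field on the regular part of the link $\{r=1\}$. To prove that it is complete we let it act on eigenfunctions (cf.\ \cite[Lemma 2.17]{DS}). The link is a compact non-collapsed RCD space \cite{Ke}. Its eigenfunctions are Lipschitz, and its singular set has zero capacity \cite{CN}. If $f$ is an eigenfunction, then $\xi f$ is a bounded solution of the same equation on the regular part, hence is again an eigenfunction. Thus $\xi$ acts on each eigenspace, and integration by parts shows that it acts skew-symmetrically. It follows that the heat kernel $p_\tau(w,w)$ is constant along the trajectories of $\xi$. This function is continuous in $w$, and its asymptotics as $\tau\to0$ determine the volume density at $w$ \cite{AHT}. So every limit point of a trajectory has density one and is regular, and $\xi$ is complete.

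By Palais' theorem the fields integrate to an action of $Sp(1)$. This action is isometric, so it extends to the completion $C$. This proves (a), including the integrality of the weights.

For (b), let $V$ be the maximal Euclidean factor of $C$. It is quaternionic because $I,J,K$ are parallel. Harmonic functions of degree one on $C$ are linear functions on $V$ \cite{CC}. For (c), the weight valuation is the unique quasi-monomial minimizer of the normalized volume \cite{LX}, and the normalized volume depends only on the completed local ring.

\emph{Case} (ii). By \cite[Theorem 1.2, Corollary 1.3]{Od}, the two cones of the stable degeneration coincide and have the same germ as $x\in X$. So Theorem \ref{thm:quoted}(2) applies. The two Levi-Civita connections differ by $O(r^{\alpha-1})$. Integrating along rays, we see that the parallel tensors $I,J,K$ converge at the rate $r^\alpha$, with all derivatives. This gives \eqref{asym}. Property (a) holds because the link is a compact manifold, (b) follows from Obata's theorem, and (c) holds as before. The class $\{C,\HH^n\}$ is closed.
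\end{proof}

\subsection{Extension from sectors}

\begin{Lem}\label{lem:hartogs}
Let $U\subset\PP^1$ be open. Let $F(z,\zeta)$ be a holomorphic function which, for every sector $\Gamma$, is defined and bounded on $(\Gamma\cap B_\varrho)\times U$ for some $\varrho=\varrho(\Gamma)>0$. Then there is a holomorphic function on some $B_\varrho\times U$ which agrees with $F$ near the vertex in every sector.
\end{Lem}

\begin{proof}
Expand along the $\C^*$-orbits: $F(az,\zeta)=\sum_{k\ge0}a^kF_k(z,\zeta)$. Each $F_k(\cdot,\zeta)$ is holomorphic and homogeneous on $C^{\sm}\setminus\{0\}$, so it lies in $R_k$ by normality. Fix a compact set $Q\subset C^{\sm}\setminus\{0\}$ with non-empty interior, contained in $B_1$. Cauchy's estimate gives $\sup_{Q\times U}|F_k|\le M^{k+1}$ for some $M$.

By the two-constants theorem on a resolution of $C$, there is $\theta\in(0,1)$ such that
\[
\sup_{B_1}|f|\le(\sup_Q|f|)^\theta(\sup_{B_2}|f|)^{1-\theta}
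\]
for all holomorphic $f$. For $f\in R_k$ we have $\sup_{B_2}|f|=2^k\sup_{B_1}|f|$, so $\sup_{B_1}|f|\le 2^{k/\theta}\sup_Q|f|$. Hence $\sum_kF_k$ converges uniformly on $B_\varrho\times U$ for small $\varrho$.
\end{proof}

\subsection{Gluing data}
For $y\in C$ put $z^0(y,\zeta)=(1+\zeta j)y$. The group $Sp(1)$ rotates the three K\"ahler forms as it does on $\HH^n$, and the $\HH^*$-orbits are quaternionic. It follows that $(y,\zeta)\mapsto(z^0(y,\zeta),\zeta)$ identifies the part of $Z(g_C)$ over $\C$ with $C^{\sm}\times\C$, and that $z^0(\cdot,\zeta)^*\sigma_C=\sigma_C(\zeta)$. Near $\zeta=\infty$ the fiber coordinate is $\zeta^{-1}z$. Since $1+\zeta^*j=\zeta^*j(1+\zeta j)$, the real structure becomes
\[
\iota(z,\zeta)=(\zeta^*jz,\zeta^*).
\]
We deform this picture by changing the transition map over $\An=\{1/2<|\zeta|<2\}$.

\begin{defn}
A \emph{gluing datum} on $B_\varrho$ is a holomorphic family of symplectic open embeddings $G_\zeta\colon B_\varrho\to C$, $\zeta\in\An$, such that $G(z,\zeta)=(G_\zeta(z),\zeta)$ satisfies $(\iota G)^2=\id$ wherever it is defined. We put
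\[
\|G-\id\|=\max_i\sup_{B_1\times\An}|x_i\circ G-x_i|.
\]
A \emph{section} of $G$ is a pair of holomorphic maps $\gamma\colon\{|\zeta|<2\}\to B_\varrho$ and $\gamma'\colon\{1/2<|\zeta|\le\infty\}\to C$ with
\[
G_\zeta(\gamma(\zeta))=\zeta\,\gamma'(\zeta)\qquad(\zeta\in\An).
\]
It is a \emph{twistor line} through $\gamma(0)$ if $\gamma'(\zeta)=j\gamma(\zeta^*)$. Equivalently, the graph of $\gamma$ over $\An$ is $\iota G$-invariant. A twistor line is \emph{regular} if it lies in the smooth locus and its normal bundle in the glued space is $\O(1)^{\oplus2n}$.
\end{defn}

The following is the standard local twistor construction.

\begin{Lem}[{\cite{Kod}, \cite[\S3(F)]{HKLR}}]\label{lem:kod}
Fix a regular twistor line of $G$. For each holomorphic transition map close to $G$, there is a unique nearby section with prescribed nearby values $\gamma(0)$ and $\gamma'(\infty)$. It depends continuously on the transition map, and holomorphically on these values and on holomorphic parameters.

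Let $z(y,\cdot)$ be the map $\gamma$ with $\gamma(0)=y$ and $\gamma'(\infty)=jy$. If the transition map is a gluing datum, then $z(y,\cdot)$ is a regular twistor line and
\begin{equation}\label{defomega}
z(\cdot,\zeta)^*\sigma_C=\sigma_C-2\ii\,\zeta\omega+\zeta^2\bar\sigma_C .
\end{equation}
Here $(\omega,\sigma_C)$ is a possibly indefinite hyperK\"ahler structure, and $(y,\zeta)\mapsto z(y,\zeta)$ is holomorphic on its twistor space.
\end{Lem}

Without the reality condition, we still define a complex $2$-form $\omega$ by the coefficient of $\zeta$ in \eqref{defomega}.

Take a continuous path of gluing data starting at $\id$, and $y\in C^{\sm}$. By Lemma \ref{lem:kod} there is at most one continuous path of regular twistor lines through $y$ starting at $z^0(y,\cdot)$. If it exists, we say that the line through $y$ \emph{continues} along the path. The metric obtained in this way is positive definite, since its signature is constant along the path.

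\begin{defn}\label{def:normal}
A germ of gluing datum at the vertex is \emph{normal} if
\[
x_i\circ G_\zeta=x_i+\sum_{p,q\ge1}\zeta^{-q}f_{i,p,q},\qquad f_{i,p,q}\in R_{d_i+p+q},
\]
with $\sup_{B_1}|f_{i,p,q}|\le M^{p+q}$ for some $M$. We call $p+q$ the \emph{weight} of a term.
\end{defn}

For such $G$ and small $a,b\in\C$ we define $G^{a,b}_\zeta=\delta_a^{-1}G_{a\zeta/b}\,\delta_a$ on $B_1\times\An$. Explicitly,
\begin{equation}\label{Gab}
x_i\circ G^{a,b}_\zeta=x_i+\sum_{p,q\ge1}a^pb^q\zeta^{-q}f_{i,p,q}.
\end{equation}
This is holomorphic in $(a,b)$, and it is the identity when $ab=0$. The map $(z,\zeta)\mapsto(az,a\zeta/\bar a)$ commutes with $\iota$, so $G^{a,\bar a}$ is a gluing datum. We abbreviate $G^{t,t}$ to $G^t$.

If $G\ne\id$, its terms of lowest weight $k\ge2$ form a family of symplectic vector fields $\xi$ of weight $k$. The form $\sigma_C(\xi,\cdot)$ is closed of degree $k+2$, so it is the differential of an element of $R_{k+2}$. Therefore
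\begin{equation}\label{lowest}
f_{i,p,q}=0\quad\text{for }p+q<d-2 .
\end{equation}

\section{The twistor space along the vertex}\label{sec:vertex}

\begin{Thm}\label{thm:normal}
Let $(X,x,g,\sigma)$ be asymptotic to a hyperK\"ahler cone $C$. Then there are a biholomorphism $\Phi\colon(C,0)\to(X,x)$, a normal gluing datum $G$, and maps $\Theta_\zeta$ \textup{(}$\zeta\in\C$\textup{)} to $X^{\sm}$, defined near the vertex in every sector, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The map $(z,\zeta)\mapsto(\Theta_\zeta(z),\zeta)\in Z(g)$ is holomorphic, $\Theta_\zeta^*\sigma(\zeta)=\sigma_C$, and $\Theta_0=\Phi$.
\item $\Theta_{\zeta^*}(\zeta^*jG_\zeta(z))=\Theta_\zeta(z)$.
\item $\delta_t^{-1}\Phi^{-1}\Theta_\zeta\delta_t\to(1+\zeta j)^{-1}$ as $t\to0$, smoothly on compact subsets of $(C^{\sm}\setminus\{0\})\times\C$.
\end{enumerate}
\end{Thm}

The proof takes up this section. Let $\varphi$ be as in \eqref{asym}.

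\subsection{Attaching a divisor}
Let $\Sigma\subset C^{\sm}\setminus\{0\}$ be a small complex ball of codimension one, transverse to the $\C^*$-orbits. Let $\mathcal M$ be the product of $\Sigma$ with the total space of $\O_{\PP^1}(1)$. We use coordinates $(s,\lambda,\zeta)$ for $\zeta\ne\infty$, and the fiber coordinate $\lambda'=\lambda/\zeta$ near $\infty$. Let $D=\Sigma\times\PP^1$ be the zero section.

The formula $z=\lambda s$ defines a local biholomorphism $\mathcal M\setminus D\to Z(g_C)$, whose image lies over a sector. Compose it with $\varphi\times\id$ and pull back the complex structure of $Z(g)$. Near $D$ this gives a complex structure $\mathbb J$ on $\mathcal M\setminus D$. Write $\mathbb J_0$ for the standard one.

\begin{Claim}\label{claim:div}
The structure $\mathbb J$ extends to a complex manifold structure on a neighborhood of $D$. Near each point of $D$ there are holomorphic coordinates $(\hat s,\hat\lambda,\zeta)$ with $D=\{\hat\lambda=0\}$ and
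\[
(\hat s,t^{-1}\hat\lambda)(s,t\lambda,\zeta)\to(s,\lambda)\qquad(t\to0)
\]
smoothly on compact subsets of $\{\lambda\neq0\}$. The same holds with $\lambda'$ near $\zeta=\infty$. In particular, the complex structure and the normal bundle of $D$ are unchanged.
\end{Claim}

\begin{proof}
Locally put $\lambda=\tau^m$ with $m\alpha$ large. Use the frame $\tau\partial_\tau,\partial_s,\partial_\zeta$ and its conjugate. By \eqref{asym}, the coefficients of $\mathbb J-\mathbb J_0$ and all their derivatives along this frame are $O(|\tau|^{m\alpha})$. So their ordinary derivatives of order $k$, in the coordinate frame, are $O(|\tau|^{m\alpha-1-k})$. Hence $\mathbb J$ extends over $\tau=0$ as a structure of class $C^4$ which agrees with $\mathbb J_0$ there to fourth order. It is integrable by continuity.

The Newlander--Nirenberg theorem \cite{NW} gives holomorphic coordinates of class $C^4$. The group $\Z/m$ acts holomorphically and fixes the hypersurface $\tau=0$ pointwise. Linearizing the action gives coordinates $(\hat s,\hat\tau,\zeta)$, where $\hat s$ is invariant and equals $s$ on $\tau=0$, and $\hat\tau$ transforms like $\tau$.

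Write $\hat\tau=c(s,\zeta)\tau+O(|\tau|^2)$. The first-order term of the Cauchy--Riemann equation shows that $c$ is holomorphic. Dividing by $c(\hat s,\zeta)$, we may assume $c=1$. Put $\hat\lambda=\hat\tau^m$. The asserted convergence holds in $C^0$, hence smoothly by elliptic regularity. The transition maps between these charts are continuous, and holomorphic off $D$. So they are holomorphic.
\end{proof}

\subsection{Sections through the vertex}
The normal bundle $\mathcal N$ of $P_s=\{s\}\times\PP^1$ is an extension of $\O(1)$ by $\O^{\oplus(2n-1)}$. Thus $H^1(\mathcal N)=0$, and the sections of $\mathcal M\to\PP^1$ near $P_s$ form a manifold with tangent space $H^0(\mathcal N)$ \cite{Kod}.

Those which meet $D$ over $\zeta=\infty$ form a smooth hypersurface $\mathcal P$ of this manifold. Its tangent space is $H^0(\mathcal N')$, where $\mathcal N'\subset\mathcal N$ is the preimage of $\O(1)(-\infty)$. The bundle $\mathcal N'$ is trivial.

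To a member of $\mathcal P$ assign the point $s\in\Sigma$ where it meets $D$ over $\infty$, and the number $\lambda=\lim_{\zeta\to\infty}\zeta\hat\lambda'$. The differential of this map is the evaluation $H^0(\mathcal N')\to\mathcal N'|_\infty$, which is an isomorphism. So $(s,\lambda)$ are local coordinates on $\mathcal P$.

Every member has intersection number one with $D$. Hence the members with $\lambda\ne0$ meet $D$ only over $\infty$, and those with $\lambda=0$ are the curves $P_s$. By holomorphic dependence, the member $(s,\lambda)$ satisfies
\begin{equation}\label{member}
\hat s=s+O(t),\qquad \hat\lambda=\lambda(1+O(t)),\qquad t=\frac{|\lambda|}{1+|\zeta|}.
\end{equation}
Near $\infty$ the second formula is to be read for $\zeta\hat\lambda'$.

For $z=\lambda s$, let $(\Theta_\zeta(z),\zeta)\in Z(g)$ be the image of the point of this member over $\zeta\in\C$. Two ways of writing $z=\lambda s$ are related by a change $(s,\lambda)\mapsto(s_1(s),c(s)\lambda)$. Such a change preserves $\mathbb J$ and is continuous across $D$, so it identifies the two families $\mathcal P$. Thus $\Theta_\zeta$ is well defined near the vertex in every sector, for all $\zeta\in\C$ at once. It is holomorphic as stated in (1).

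Claim \ref{claim:div} and \eqref{member} give the following comparison.
\begin{quote}
$(*)$ Let $z$ be close to the vertex in a fixed sector, and put $t=r(z)/(1+|\zeta|)$. Rescale the source by $r(z)^{-1}$ and the target by $t^{-1}$. Then, near $z$, the maps $\varphi^{-1}\Theta_\zeta$ and $(1+\zeta j)^{-1}$ differ by $o(1)$ in every $C^k$-norm as $t\to0$.
\end{quote}
This applies both when $z\to0$, and when $z$ is fixed and $\zeta\to\infty$.

At a fixed $z$, the form $\Theta_\zeta^*\sigma(\zeta)$ is an entire function of $\zeta$. By $(*)$ and \eqref{asym} it tends to $\sigma_C$ as $\zeta\to\infty$. So it equals $\sigma_C$.

By Lemma \ref{lem:hartogs}, $\Theta_0$ extends to a holomorphic map $\Phi\colon(C,0)\to(X,x)$. If $\varphi$ is holomorphic, $(*)$ says that $x_i\circ\varphi^{-1}\Phi-x_i$ has weighted order greater than $d_i$. So $\varphi^{-1}\Phi$ is an automorphism of the germ. In the isolated case, $(*)$ applies in all directions at once and shows that $\Phi$ is a diffeomorphism of punctured neighborhoods. It is then a biholomorphism by normality. In both cases (1) and (3) follow.

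\subsection{The gluing datum}
We have $(1+\zeta j)^{-1}z=(1+\zeta^*j)^{-1}(\zeta^*jz)$. Apply $(*)$ to $\Theta_\zeta$ at $z$ and to $\Theta_{\zeta^*}$ at $\zeta^*jz$. By the inverse function theorem, equation (2) has a unique solution $G_\zeta(z)$ close to $z$ at the scale $r(z)$.

For each $c>0$, this solution is defined for all $|\zeta|>c$ and all $z$ near the vertex in a given sector. It is holomorphic in $(z,\zeta)$, because the real structures of both twistor spaces are antiholomorphic. Again by $(*)$, its distance from $z$ is $o(r(z))$ as $z\to0$, and tends to $0$ as $\zeta\to\infty$.

By Lemma \ref{lem:hartogs}, $G_\zeta$ extends to a family of maps of the germ $(C,0)$, holomorphic in $\zeta\in\PP^1\setminus\{0\}$, with $G_\infty=\id$. Each of them is the identity plus terms of positive weight, so it is an automorphism. Equation (2) gives $(\iota G)^2=\id$. By (1), both $\iota G$ and $\iota$ pull $\sigma_C$ back to $\bar\zeta^{-2}\bar\sigma_C$ on the fibers. So $G_\zeta$ is symplectic.

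Since $G_\infty=\id$, the terms of positive weight in $G$ and in $G^{-1}$ involve only powers $\zeta^{-q}$ with $q\ge1$. Conjugation by $\iota$ turns a term of weight $k$ with the factor $\zeta^{e}$ into a term of weight $k$ with the factor
\begin{equation}\label{flip}
\overline{(\zeta^*)^{e+k}}=\pm\zeta^{-e-k}.
\end{equation}
As $G=\iota G^{-1}\iota$, its terms of weight $k$ therefore have $1\le q\le k-1$. Cauchy's estimates give the bound in Definition \ref{def:normal}. So $G$ is normal, and Theorem \ref{thm:normal} is proved. \qed

\section{Twistor lines near the singular locus}\label{sec:lines}

\subsection{The uniform estimate}
Let $\Delta\subset\C$ be a disc centered at $0$. An \emph{$\epsilon$-family} on $C$ consists of
\begin{itemize}
\item maps $G_b\colon B_1\times\An\to C$, holomorphic in all variables including $b\in\Delta$, which are gluing data for real $b$, and
\item a continuous path of gluing data on $B_1$ from $\id$ to $G_0$.
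\end{itemize}
All these maps are required to satisfy $\|G-\id\|\le\epsilon$. In this section a subscript $b$ always denotes this parameter. We continue lines first along the given path and then along $\Delta\cap\R$.

\begin{Prop}\label{prop:lines}
Let $C$ be admissible. There are $\varrho,\epsilon,A>0$ such that the following holds for every $\epsilon$-family and every $y\in B_\varrho\cap C^{\sm}$. The line through $y$ continues to all $b\in\Delta\cap\R$. The resulting form $\omega_b(y)$ extends holomorphically to $b\in\Delta$, and $|\omega_b(y)|_{g_C}\le A$ there.
\end{Prop}

The point is that $\epsilon$ and $A$ do not depend on the distance from $y$ to the singular locus. We first derive a consequence, which is also needed in the inductive proof.

\begin{Lem}\label{lem:metric}
Suppose that Proposition \ref{prop:lines} holds for $C$, and let $G$ be a normal gluing datum.
\begin{enumerate}[label=\textup{(\arabic*)}]
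\item There is a real analytic family of regular twistor lines $z(y,\cdot)$ of $G$, through all $y\in C^{\sm}$ near the vertex, with $r(z(y,\zeta))=O(r(y))$. It defines a hyperK\"ahler metric $g^G$ asymptotic to $C$. The K\"ahler form $\omega^G$ has an expansion as in \eqref{expansion} and \eqref{bound}.
\item If $G$ comes from Theorem \ref{thm:normal}, then $\Phi^*g=g^G$. Moreover $\Theta_\zeta(z(y,\zeta))=\Phi(y)$ for $y$ near the vertex in every sector.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) For small $t_0$, the maps $G^t$ with $|t|<t_0$ form an $\epsilon$-family, with constant initial path. Let $z^t$ and $\omega_t$ be the resulting lines and forms on $B_\varrho\cap C^{\sm}$. For $0<t<t_0$ and $r(y)<\varrho t$ put
\[
z(y,\cdot)=\delta_t\,z^t(\delta_t^{-1}y,\cdot).
\]
This is a twistor line of $G$ contained in $B_t$. It does not depend on $t$, by the uniqueness of continuation. So these lines define a metric $g^G$, and $\omega_t=t^{-2}\delta_t^*\omega^G$ for $t>0$.

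Expand $\omega_t=\omega_C+\sum_{k\ge1}t^k\omega^{(k)}$. Cauchy's estimate gives $|\omega^{(k)}|_{g_C}\le At_0^{-k}$ on $B_\varrho\cap C^{\sm}$. The form $\omega^{(k)}$ is homogeneous of degree $k+2$ under real dilations, so it extends to $C^{\sm}$ with
\begin{equation}\label{cauchy}
|\omega^{(k)}|_{g_C}\le A\Bigl(\frac{r}{\varrho t_0}\Bigr)^k .
\end{equation}

Next apply Lemma \ref{lem:kod} to $G^{a,b}$ and to the lines of the cone. On each compact subset of $C^{\sm}$ we obtain forms $\omega^{a,b}=\sum a^pb^q\omega_{p,q}$, holomorphic in $(a,b)$ near $0$ and real analytic in $y$. This gives \eqref{asym} with $\varphi=\id$. By \eqref{Gab} and \eqref{lowest}, the difference $\omega^{a,b}-\omega_C$ vanishes when $ab=0$ and vanishes to order $d-2$ at the origin.

The lines of $G^{a,\bar a}$ are $\zeta\mapsto a^{-1}z(ay,a\zeta/\bar a)$. Substituting them in \eqref{defomega} gives $\omega^{a,\bar a}=|a|^{-2}\delta_a^*\omega^G$. This proves \eqref{expansion}. Finally, $\omega_{p,q}$ is a Fourier coefficient of $\omega^{(p+q)}$ for the isometric circle action. So \eqref{cauchy} gives \eqref{bound}.

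(2) Let $y$ range over a compact subset of $B_\varrho\cap C^{\sm}\setminus\{0\}$, and let $t>0$ be small. By Theorem \ref{thm:normal}, the curves $\zeta\mapsto\delta_t^{-1}\Theta_\zeta^{-1}\Phi(\delta_ty)$ are twistor lines of $G^t$ through $y$. They converge to $z^0(y,\cdot)$ as $t\to0$. By Lemma \ref{lem:kod} they equal $z^t(y,\cdot)$, which is the second assertion.

Since $\Theta_\zeta^*\sigma(\zeta)=\sigma_C$, it follows that $\Phi^*\omega=\omega^G$ on a non-empty open set. Both forms are real analytic, and the smooth locus of a small ball in $C$ is connected. So they agree everywhere.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lines}}
We use induction on $\dim C-\dim V$, within a closed class containing $C$.

\medskip
\noindent\textbf{Step 1: lines in the flat factor.}
By \eqref{rank}, gluing data map $V\cap B_1$ into $V$. The identity theorem gives the same for $G_b$ with complex $b$. We look for bounded sections with values in $V$. At $G=\id$ the relevant operator is
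\[
(\gamma,\gamma')\longmapsto\bigl((\gamma-\zeta\gamma')|_{\An},\ \gamma(0),\ \gamma'(\infty)\bigr).
\]
Laurent expansion shows that it is an isomorphism between the corresponding Banach spaces of bounded holomorphic maps.

We apply the implicit function theorem. For small $\epsilon$ and small $v\in V$ there is a unique section near that of the cone with $\gamma(0)=v$ and $\gamma'(\infty)=jv$. Write $c_v=\gamma$. It satisfies
\[
c_v(\zeta)=v+\zeta jv+O(\epsilon).
\]
It is holomorphic in $b$ and in the two prescribed values, and continuous along the initial path. For gluing data, uniqueness shows that it is a twistor line.

If $C=V$, these lines are regular, because the linearized operator is invertible. Cauchy's estimates in the prescribed values bound $\omega_b$. This starts the induction. From now on $C\ne V$.

\medskip
\noindent\textbf{Step 2: points outside the flat factor.}
Let $y_0\in C\setminus V$ with $r(y_0)\le1/10$. We prove the conclusion of the proposition for all smooth points near $y_0$, with constants depending on $y_0$.

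At $y_0$ the metric $g_C$ is asymptotic to a cone $C_1$ in the class. Let $\Phi$, $\Theta$ and the normal datum $F$ on $C_1$ be given by Theorem \ref{thm:normal}. Since $\Phi$ is symplectic, \eqref{rank} shows that the flat factor of $C_1$ is larger than $V$. So Proposition \ref{prop:lines} and Lemma \ref{lem:metric} hold for $C_1$. Let $z(y,\cdot)$ be the lines of $F$. After shrinking the neighborhood of the vertex, their invariance under $\iota F$ extends them to $|\zeta|<3$.

The map
\[
\Psi(w,\zeta)=\bigl((1+\zeta j)\Theta_\zeta(w),\zeta\bigr)\in C\times\C
\]
is holomorphic. By Lemma \ref{lem:hartogs} it extends to a neighborhood of $\{0\}\times\{|\zeta|<3\}$ in $C_1\times\C$. By Theorem \ref{thm:normal} and Lemma \ref{lem:metric}(2), it is fiberwise symplectic and satisfies
\begin{equation}\label{Psi}
\Psi\circ\iota F=\iota\circ\Psi,\qquad
\Psi(z(y,\zeta),\zeta)=(z^0(\Phi(y),\zeta),\zeta).
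\end{equation}
These identities hold first in sectors, and then everywhere by analyticity.

We claim that $\Psi$ is an open embedding near $\{0\}\times\{|\zeta|\le5/2\}$. For smooth points $u\in C$ near $z^0(y_0,\zeta)$, put
\[
\Xi(u,\zeta)=\bigl(z(\Phi^{-1}((1+\zeta j)^{-1}u),\zeta),\,\zeta\bigr).
\]
This map is holomorphic by Lemma \ref{lem:kod}, and it is bounded. It extends over the singular points by normality, and it sends $(z^0(y_0,\zeta),\zeta)$ to $(0,\zeta)$. By \eqref{Psi} we have $\Psi\circ\Xi=\id$. So $\Xi$ is a closed embedding between irreducible germs of the same dimension, and is therefore an isomorphism. The claim follows by compactness.

Let $\epsilon_1$ be the constant of Proposition \ref{prop:lines} for $C_1$, decreased if necessary. Fix $t_1>0$ so small that $\|F^t-\id\|\le\epsilon_1/2$ for $0\le t\le t_1$, and that $\Psi_1=\Psi\circ(\delta_{t_1}\times\id)$ embeds $B_3\times\{|\zeta|<5/2\}$ openly in $B_1\times\C$.

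Given an $\epsilon$-family on $C$, replace each of its maps $G$ by
\[
\widetilde G=\iota\circ\Psi_1^{-1}\circ\iota\circ G\circ\Psi_1 .
\]
By \eqref{Psi}, $G=\id$ gives $\widetilde G=F^{t_1}$. So for small $\epsilon$, all the maps $\widetilde G$ are defined on $B_1\times\An$ and lie within $\epsilon_1/2$ of $F^{t_1}$. They are holomorphic in $b$, and they are gluing data whenever $G$ is one. Prefixing the path $F^t$, $0\le t\le t_1$, we obtain an $\epsilon_1$-family on $C_1$.

Apply the induction hypothesis to this family. By \eqref{Psi}, $\Psi_1$ carries the lines obtained for $F^{t_1}$ to the lines $z^0$ of $C$. So it carries their continuations to the required continuations, for all smooth points near $y_0$. The forms are related by $(\Phi\delta_{t_1})^*\omega_b=t_1^2\,\widetilde\omega_b$, and the map $\Phi\delta_{t_1}$ does not depend on $b$. Hence $\omega_b$ extends holomorphically to $\Delta$ and is bounded with respect to $g_{C_1}$. By Lemma \ref{lem:metric}, $\Phi^*g_C$ and $g_{C_1}$ are uniformly equivalent near the vertex. This finishes Step 2.

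The set $S=\{0\}\times\{y'\in C'\mid r(y')=1/10\}$ is compact and disjoint from $V$. So the conclusion holds near $S$ with uniform constants $\epsilon'$ and $A'$.

\medskip
\noindent\textbf{Step 3: points near the flat factor.}
Let $y=(v,y')\in B_\varrho\cap C^{\sm}$, with $\varrho$ and $\epsilon$ small. Then $y'\neq0$. Put $t=10\,r(y')$. We may assume $t\le1/2$ and $r(c_v(\zeta))\le1/4$.

For each map $G$ of the family, we recenter at the section $c_v$ of Step 1 and rescale:
\[
H_\zeta(z)=G_\zeta(z+c_v(\zeta))-G_\zeta(c_v(\zeta)),\qquad
\widehat G_\zeta=\delta_t^{-1}H_\zeta\,\delta_t .
\]
Here addition and subtraction are translations along $V$. On $B_{1/2}$ we have $|x_i\circ H_\zeta-x_i|\le2\epsilon$.

If $G$ is a gluing datum, $H_\zeta$ is an automorphism of the germ $(C,0)$. By Definition \ref{def:cone}(c), the function $x_i\circ H_\zeta-x_i$ then has weighted order at least $d_i$. The same holds for complex $b$ by the identity theorem. The Schwarz lemma on the $\C^*$-orbits now gives
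\[
|x_i\circ H_\zeta-x_i|\le2\epsilon(2t)^{d_i}\quad\text{on }B_t .
\]
Therefore $\|\widehat G-\id\|\le2^{1+\max d_i}\epsilon$. This bound is independent of $v$ and $t$, and we choose $\epsilon$ so that it is at most $\epsilon'$.

Put $T(z,\zeta)=(\delta_tz+c_v(\zeta),\zeta)$. When $G$ is a gluing datum, $c_v$ is a twistor line, and this gives $\iota\widehat G=T^{-1}(\iota G)T$. So $\widehat G$ is a gluing datum, and $T$ carries its lines to lines of $G$. When $G=\id$ we have $\widehat G=\id$, and $T$ carries the lines $z^0$ to lines $z^0$.

Thus the maps $\widehat G$ form an $\epsilon'$-family. Apply Step 2 near the point $(0,\delta_t^{-1}y')\in S$, and transport the lines by $T$. This continues the line through $y$. At $\zeta=0$ the map $T$ is $T_0(z)=\delta_tz+v$, which does not depend on $b$. It satisfies $T_0^*\omega_b=t^2\widehat\omega_b$ and $T_0^*g_C=t^2g_C$. Hence $\omega_b(y)$ extends holomorphically to $\Delta$, with $|\omega_b(y)|_{g_C}\le A'$. \qed

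\section{The proof of the main theorems}\label{sec:proof}

\subsection{Two rigidity lemmas}
Let $C$ be admissible. We say that a form has \emph{bidegree} $(p,q)$ if it transforms like $\omega_{p,q}$ in \eqref{expansion}.

\begin{Lem}\label{lem:chart}
Let $G$ be a normal gluing datum. Let $\psi\ne\id$ be an automorphism of $(C,0)$ with $\delta_t^{-1}\psi\delta_t\to\id$ as $t\to0$. Then, for some $k\ge1$, we have $|\psi^*\omega^G-\omega^G|_{g_C}=O(r^k)$ in every sector, and the expansion of $\psi^*\omega^G$ has a non-zero term of bidegree $(k,0)$.
\end{Lem}

\begin{proof}
The first non-trivial term of $\psi$ is a holomorphic vector field $\xi\neq0$ of some weight $k\ge1$. The leading term of $\psi^*\omega^G-\omega^G$ is $\mathcal L_\xi\omega_C+\mathcal L_{\bar\xi}\omega_C$. Its two summands have bidegrees $(k,0)$ and $(0,k)$, and $\omega^G$ has no terms of these bidegrees.

Suppose $\mathcal L_\xi\omega_C=0$. Then the non-zero $(0,1)$-form $\omega_C(\xi,\cdot)$ is closed, hence antiholomorphic. It has degree $k+2$ under real dilations, so the circle acts on it with weight $-(k+2)$. But the circle preserves $\omega_C$ and acts on $\xi$ with weight $k$. This is a contradiction.
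\end{proof}

\begin{Lem}\label{lem:inj}
If two normal gluing data $G$ and $F$ first differ in weight $k$, then the terms of $\omega^G$ and $\omega^F$ with $p+q=k$ do not all agree.
\end{Lem}

\begin{proof}
The difference in weight $k$ is a non-zero vector field $\xi=\sum_{q=1}^{k-1}\zeta^{-q}\xi_q$, where each $\xi_q$ is holomorphic of weight $k$. By Lemma \ref{lem:kod}, the lines of $G^t$ and $F^t$ through $y$ differ by $t^k\eta(y,\zeta)+O(t^{k+1})$. Here $\eta$ is tangent to $C$ at $z=z^0(y,\zeta)$, and is holomorphic in $\zeta$ for fixed $y$. Regard $\eta$ as a $\zeta$-dependent vector field in the variable $z$. It has weight $k$ under real dilations.

The terms of order $t^k$ in the equation of a twistor line and in \eqref{defomega} give
\[
\xi+\eta=\iota_*\eta,\qquad
z^0(\cdot,\zeta)^*d\bigl(\sigma_C(\eta,\cdot)\bigr)=-2\ii\,\zeta\sum_{p+q=k}(\omega^G_{p,q}-\omega^F_{p,q}).
\]
Suppose that the last sum vanishes. Then the $(1,0)$-form $\sigma_C(\eta,\cdot)$ is closed, so $\eta$ is holomorphic on each fiber of $Z(g_C)$. It is also holomorphic along the twistor lines. Hence it is holomorphic in $(z,\zeta)$ for $|\zeta|<2$, and involves only powers $\zeta^e$ with $e\ge0$.

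By \eqref{flip}, $\iota_*\eta$ involves only powers with $e\le-k$. The powers occurring in $\xi$ lie strictly between $-k$ and $0$. So $\xi=0$, a contradiction.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{prop:input}, $g$ is asymptotic to an admissible cone $C$. From here on we use only this property. Theorem \ref{thm:normal} gives a symplectic biholomorphism $\Phi$ and a normal datum $G$. By Proposition \ref{prop:lines} and Lemma \ref{lem:metric}, we have $\Phi^*\omega=\omega^G$, and \eqref{expansion} and \eqref{bound} hold.

Let $\Phi'$ also satisfy \eqref{expansion} and \eqref{bound}. By Definition \ref{def:cone}(c), the maps $\delta_t^{-1}\Phi^{-1}\Phi'\delta_t$ converge to a graded automorphism $\kappa$. Comparing leading terms gives $\kappa^*\omega_C=\omega_C$. Put $\psi=\Phi^{-1}\Phi'\kappa^{-1}$. The form $\psi^*\omega^G=(\kappa^{-1})^*\Phi'^*\omega$ has no term of bidegree $(k,0)$ with $k\ge1$. So $\psi=\id$ by Lemma \ref{lem:chart}, and $\Phi'=\Phi\kappa$.
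\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) By Lemma \ref{lem:metric}, each normal datum $G$ gives a germ $(C,0,g^G,\sigma_C)$ asymptotic to $C$. By Theorem \ref{thm:normal} and the same lemma, every germ asymptotic to $C$ arises in this way. The preceding proof applies to all of them.

An element $\kappa\in K_C$ commutes with $\HH^*$, so $\kappa^*g^G=g^{\kappa^{-1}G\kappa}$. Conversely, let $\kappa$ be a symplectic automorphism of the germ with $\kappa^*g^G=g^F$. The uniqueness just proved gives $\kappa\in K_C$. Then $F=\kappa^{-1}G\kappa$ by Lemma \ref{lem:inj}. This establishes the bijection.

It remains to find a bounded potential. On the smooth locus of a small ball we have $0<\omega^G\le2\omega_C$. Integration along rays gives a bounded real $1$-form $\beta$ with $d\beta=\omega^G$. This smooth locus carries a complete K\"ahler metric, its canonical bundle is flat for $g_C$, and $\ii\partial\bar\partial r^2=2\omega_C$. So the $L^2$-estimate with weight $r^2$ \cite[Chapter VIII, \S6]{De} solves $\bar\partial f=\beta^{0,1}$. Hence $\omega^G=\ii\partial\bar\partial u$ for a smooth real function $u$.

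Both $u$ and $r^2-u$ are plurisubharmonic on the smooth locus of a normal space. So both extend over the singular locus and are locally bounded above. Thus $u$ is locally bounded.

(2) Put $k=d-2$. Let $\mathfrak g$ be the span of the vector fields $\zeta^{-q}\{f,\cdot\}$ with $f\in R_d$ and $1\le q\le k-1$. Its complex dimension is $(d-3)\dim R_d>0$. By \eqref{flip}, $\iota_*$ is an antilinear involution of $\mathfrak g$. So there is $0\ne\xi\in\mathfrak g$ with $\iota_*\xi=-\xi$.

The time-one flow $G$ of $\xi$ is defined near the vertex and is a normal gluing datum. Lemma \ref{lem:inj}, with $F=\id$, shows that $\omega^G-\omega_C$ has a non-zero term of order $r^{d-2}$.

Suppose that $|\varphi^*g^G-g_C|_{g_C}=o(r^{d-2})$ for an automorphism $\varphi$ of $(C,0)$. The limit $\kappa$ of $\delta_t^{-1}\varphi\delta_t$ is an isometry, so $\psi=\varphi\kappa^{-1}$ satisfies the same estimate. Then either $\psi=\id$, or the integer given by Lemma \ref{lem:chart} exceeds $d-2$. In both cases $|\omega^G-\omega_C|_{g_C}=o(r^{d-2})$ in every sector. This is a contradiction.
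\end{proof}

\begin{ex}
For the surface singularities of types $A$ and $D$ we have $d=4$. For $E_6$, $E_7$, $E_8$ we have $d=6,8,12$, so the optimal exponents are $4,6,10$. This agrees with the count of invariant curvature jets on the orbifold cover.

At the most singular points of O'Grady's ten-dimensional moduli space, the cone is $\overline O_{[2,2]}\times\C^4$ with $O_{[2,2]}\subset\mathfrak{sp}_4$ (see \cite[\S6.2]{NO}). Here the singular locus has two strata and $d=4$. Theorem \ref{main} shows that near such a point the Ricci-flat metric agrees with the cone metric up to a factor $1+O(r^2)$, on the entire smooth locus.
\end{ex}

\end{document}
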